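\documentclass[a4paper,12pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bT}{\mathbf{T}_{2n,g_n}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}
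\newcommand{\Var}{\operatorname{Var}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\begin{document}

\title{\textbf{Cutoff and the spectral gap for random walk\\ on high genus triangulations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that simple random walk on a uniform triangulation whose genus is proportional to its size $n$ has a cutoff when it starts from a typical vertex. The cutoff occurs at time $\h^{-1}\log n$, where $\h$ is the entropy of the walk on the hyperbolic local limit. From the worst starting vertex there is no cutoff: the mixing time and the inverse spectral gap are both of order $\log^2 n$.
\end{abstract}

\section{Introduction}

A uniform triangulation with $2n$ faces and genus proportional to $n$ is a discrete model of a random hyperbolic surface. The subject of this paper is the time that simple random walk needs to reach equilibrium on such a triangulation.

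On large planar maps the walk is slow: it is recurrent on the local limit~\cite{GN} and subdiffusive~\cite{BC13,GH}. In high genus, Budzinski and Louf~\cite{BL} proved that the local limit is one of the \emph{planar stochastic hyperbolic triangulations} (PSHT) of~\cite{Cur,Bud18}, on which the walk escapes at linear speed.

Much of the global geometry in high genus has been described since then. Budzinski, Chapuy and Louf~\cite{BCL} proved an isoperimetric inequality, and showed that the diameter and the inverse Cheeger constant have order $\log n$. Louf~\cite{Louf} obtained the same order for the separating systole, along with new enumerative estimates which are our starting point. Lions and Louf~\cite{LL} found large expander subgraphs. Lions studied local limits in the presence of boundaries~\cite{Lions1}, and then determined typical distances to first order~\cite{Lions2}. These results bound the mixing time by powers of $\log n$, but do not locate it.

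For sparse random graphs, the answer is known. Random regular graphs exhibit \emph{cutoff}, an abrupt convergence to equilibrium~\cite{LS}. On the giant component of an Erd\H{o}s--R\'enyi graph, the worst-case mixing time has order $\log^2 n$~\cite{FR08,BKW}, while Berestycki, Lubetzky, Peres and Sly~\cite{BLPS} showed that from a typical vertex there is a cutoff, at a time given by the entropy of the walk on the local limit. That proof, like its extensions (see e.g.~\cite{HSS}), relies on the tree structure of the limit. Another route to cutoff, followed for hyperbolic surfaces~\cite{GK} and for quotients of groups~\cite{BoLa}, needs sharp spectral information. High genus triangulations have a one-ended local limit and a vanishing spectral gap, so neither approach applies directly. We show that they nevertheless behave like the giant component.

Throughout, $(g_n)$ is a sequence with $g_n/n\to\theta\in(0,1/2)$, and $\bT$ is uniform among rooted triangulations with $2n$ faces and genus $g_n$. Let $\rho$ be its root vertex, $(X_t)$ the simple random walk started at $\rho$, $P$ its transition matrix and $\pi$ its stationary law. Write
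\[\Delta_x(t)=\|P^t(x,\cdot)-\pi\|_{\mathrm{TV}}.\]
Let $\TT$ be the PSHT that is the local limit of $\bT$. Its \emph{entropy} $\h=\h(\theta)\in(0,\infty)$ is the almost sure limit of $-\frac1k\log P^k(X_0,X_k)$ for the walk on $\TT$ (see Lemma~\ref{lem_entropy}).

\begin{theorem}\label{thm_cutoff}
The walk on $\bT$ started at the root has a cutoff at time $\h^{-1}\log n$. That is, for every $\eps\in(0,1)$,
\[\Delta_\rho\Big(\Big\lfloor(1-\eps)\frac{\log n}{\h}\Big\rfloor\Big)\to1
\qquad\text{and}\qquad
\Delta_\rho\Big(\Big\lceil(1+\eps)\frac{\log n}{\h}\Big\rceil\Big)\to0\]
in probability as $n\to\infty$. The same holds if $\rho$ is replaced by a uniform vertex.
\end{theorem}

The main step is to show that the walk keeps gaining entropy at the rate prescribed by the local limit for as long as the size of the triangulation allows.

\begin{theorem}\label{thm_kernel}
Let $a>0$ and $t=t_n\sim a\log n$. Then, in probability,
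\[\frac{-\log P^t(\rho,X_t)}{\log n}\to\min(a\h,1).\]
\end{theorem}

The starting point has to be typical. Let $\trel$ be the inverse of the spectral gap of $P$, and let $\tmix(\eps)=\min\{t:\max_x\Delta_x(t)\le\eps\}$.

\begin{theorem}\label{thm_worst}
There are constants $0<c<C$, depending on $\theta$, such that with probability tending to $1$ (whp), both $\trel$ and $\tmix(1/4)$ lie between $c\log^2n$ and $C\log^2n$. There is no worst-case cutoff: for $\eps$ small enough, $\tmix(\eps)\ge2\,\tmix(1/4)$ whp.
\end{theorem}

To prove Theorem~\ref{thm_kernel}, we bound the probability that two independent walks both behave typically and end at the same vertex. As in the trace method of Broder and Shamir~\cite{BS}, the bound depends on the topology of the closed path that they form.

First, the probability that this path does not bound a region of area $O(\log n)$ is at most $n^{-1+o(1)}$. Like~\cite{Louf}, we cut the surface and fill the resulting boundaries. The usual filling loses a factor exponential in the perimeter, which here is a power of $n$. We remove this loss by filling each boundary with explorations of $\TT$ (Section~\ref{sec_fail}).

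Second, if the closed path bounds a small region, then the two walks stay at bounded distance from each other most of the time (Section~\ref{sec_bigon}). A typical walk follows a given path in this way with probability at most $e^{-\h t+o(t)}$. This replaces the tree structure in~\cite{BLPS}. It is in the spirit of the continuity of entropy on hyperbolic groups~\cite{EK}, and it uses the local convergence only at fixed radii.

Theorem~\ref{thm_worst} is simpler. It combines the isoperimetric inequality of~\cite{BCL} with known techniques.

\section{Definitions and notations}

The letters $c,C$ denote positive constants that do not depend on $n$ and may change from line to line.

\subsection{Maps}

A \emph{triangulation} is a connected closed oriented surface obtained by gluing the sides of finitely many triangles in pairs, with a distinguished oriented edge, the root. Loops and multiple edges are allowed. Let $\tau(n,g)$ count the triangulations with $2n$ faces and genus $g$. They have $3n$ edges and $n+2-2g$ vertices.

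Let $\T_{p_1,\dots,p_k}(m,g)$ be the set of maps of genus $g$ made of $m$ triangles and $k$ other faces, the \emph{boundaries}. These are simple, vertex-disjoint, of lengths $p_1,\dots,p_k$, and each carries a root. Given a triangulation $T$, double its root edge and draw a loop at the root vertex inside the resulting digon. This adds one triangle and a boundary of length $1$, and we call the result $\widehat T$. For $g\ge1$ we have
\begin{equation}\label{eq_root}
|\T_1(2n+1,g)|=\tau(n,g),\qquad |\T_{1,1}(2n,g)|\le(6n+6)\,\tau(n+1,g).
\end{equation}
Indeed, $T\mapsto\widehat T$ is a bijection, and a boundary of length $1$ can be closed by a \emph{cap}, that is, a triangle with two sides glued to each other.

A set $A$ of faces is \emph{connected} if it is connected in the dual graph. It is a \emph{bond} if both $A$ and its complement are non-empty and connected. We write $\partial A$ for the set of edges with exactly one side in $A$. We say that $A$ \emph{fills} a pair of paths if $\partial A$ is the set of edges that the two paths traverse an odd number of times in total.

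For a set $U$ of vertices, $\vol U$ is the sum of their degrees and $\partial U$ is the set of edges with exactly one endpoint in $U$. The graph distance is $d$, and $B_r(x)$ is the set of vertices within distance $r$ of $x$.

\subsection{Random walk}

At each step the walk follows a uniform oriented edge out of its current vertex. It is reversible with respect to $\pi(x)=\deg(x)/6n$. We write $\bP_x$ for its law in a given triangulation, and $\PP$ for the joint law of $\bT$ and of the walk started at $\rho$. The law of $\bT$ is invariant under uniform rerooting. We may therefore think of $\rho$ as sampled from $\pi$ after the triangulation, and after any set of vertices chosen from it. The walk is then stationary.

Norms are those of $L^2(\pi)$, and $\cE(f)=\langle f,f-Pf\rangle$. Summing the inequality $ab+bc+ca\ge-\frac12(a^2+b^2+c^2)$ over the faces gives $\langle f,Pf\rangle\ge-\frac12\|f\|^2$. Hence the spectrum of $P$ lies in $[-\frac12,1]$.

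\subsection{Peeling and the local limit}

An \emph{explored region} $\e$ is a planar map made of triangles, a boundary of length $1$, and one more simple face called the \emph{hole}. Its \emph{size} $|\e|$ is its number of triangles, and its \emph{perimeter} is the length of the hole. We write $\e\subset\widehat T$ if $\widehat T$ is obtained by gluing a triangulation with a simple boundary into the hole.

A \emph{peeling exploration} of $\widehat T$ starts from the boundary loop, which has size $0$ and perimeter $1$. At each step an \emph{algorithm}, that is, a function of the previous steps, selects an edge of the hole, and the triangle behind this edge is revealed. Suppose that $T$ has genus $g\ge1$ and that the current perimeter is $p$. If the third vertex of the triangle is new, the perimeter becomes $p+1$. Otherwise the hole splits into two holes, of lengths $p_1,p_2\ge1$ with $p_1+p_2=p+1$, and there are three cases:
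\begin{itemize}
\item one of the holes is filled by a disc, which we add to the explored region;
\item the holes are filled by two surfaces of positive genera, with sum $g$;
\item the holes are the two boundaries of a single surface of genus $g-1$.
\end{itemize}
In the last two cases we say that the exploration \emph{fails}, and we stop it. In an infinite triangulation of the plane it never fails, and the finite part is the one we add.

The triangulation $\TT$ has a parameter $\lambda=\lambda(\theta)\in(0,\lambda_0)$, where $\lambda_0=1/(12\sqrt3)$. We use the following known facts. The first is the main result of~\cite{BL}. The others go back to~\cite{Cur} for triangulations without loops; see~\cite{Bud18,Bud20,BL} for the present setting.
\begin{itemize}
\item[(T1)] $\bT$ converges in distribution to $\TT$ for the local topology.
\item[(T2)] If $\e$ has perimeter $p$, then $\PP(\e\subset\widehat\TT)=\w(\e):=c_p\lambda^{|\e|/2}$, where $c\beta^p\le c_p\le C\beta^p$ for some $\beta>0$.\footnote{Explicitly, $c_p=\big(\sqrt\lambda\,(8+1/z)\big)^{p-1}\sum_{i<p}\binom{2i}{i}z^i$, where $z\in(0,1/4)$ solves $\lambda=z(1+8z)^{-3/2}$.}
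\item[(T3)] Almost surely, in a peeling exploration of $\widehat\TT$, the perimeter and the size grow linearly with the number of steps. Almost surely, the balls of $\TT$ grow at most at a deterministic exponential rate.
\item[(T4)] The triangulation $\TT$ seen from the walk is stationary, reversible and ergodic.
\end{itemize}

\section{Preliminaries: enumeration}

\subsection{Previous results}

The first and last statements below are from~\cite{BL}. The other two are Theorem~2 and a case of Lemma~8 in~\cite{Louf}.

\begin{theorem}\label{thm_known}
As $n\to\infty$, the ratio $\tau(n-1,g_n)/\tau(n,g_n)$ tends to $\lambda$, the ratio $n^2\tau(n,g_n-1)/\tau(n,g_n)$ has a finite limit, and
\begin{equation}\label{eq_cut}
\sum_{n_1+n_2=n}\ \sum_{\substack{h_1+h_2=g_n\\h_1,h_2\ge1}}\tau(n_1,h_1)\tau(n_2,h_2)\le n^{-2+o(1)}\tau(n,g_n).
\end{equation}
Moreover $\tau(n,g)=n^{2g}\exp(nf(g/n)+o(n))$ uniformly in $g\le\frac{n+1}{2}$, where $f$ is bounded and continuous and $f(0)=-\log\lambda_0$.
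\end{theorem}

These statements hold for every sequence with $g_n/n\to\theta$, so they are uniform when the size and the genus are shifted by $O(\log n)$. In particular, for $|i|=O(\log n)$ and $0\le j=O(\log n)$,
\begin{equation}\label{eq_ratio}
\tau(n-i,g_n-j)\le(C/n^2)^j\,\lambda^i\,e^{|i|\,o(1)}\,\tau(n,g_n).
\end{equation}
For each $\eps>0$ we have $f(x)\le f(0)+\eps/2+C_\eps x$. Increasing $C_\eps$, we get for all $m\ge1$ and $j\ge0$
\begin{equation}\label{eq_small}
\tau(m,j)\le C_\eps\,(C_\eps m^2)^j\,(e^\eps/\lambda_0)^m .
\end{equation}

\subsection{Additional results}

\begin{lemma}\label{lem_degree}
For all fixed $k$ and $r$, the quantities $\EE[\deg(\rho)^k]$ and $\EE|B_r(\rho)|$ are bounded in $n$.
\end{lemma}

\begin{proof}
In the dual cubic map, $\rho$ is a face, whose sides we number from the root. For $1\le j<\deg\rho$, draw a chord of this face between new vertices placed on sides $0$ and $j$. Root the new map on the chord, in the face that contains the sides in between. This face has degree at least $j$. The genus is unchanged, and erasing the chord gives back the original map and $j$. Therefore
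\[\tau(n,g)\,\EE_{n,g}\Big[\sum_{1\le j<\deg\rho}j^k\Big]\le\tau(n+1,g)\,\EE_{n+1,g}\big[\deg(\rho)^k\big],\]
where the indices give the size and the genus. The first claim follows by induction on $k$.

The expected number of paths of length $j$ from $\rho$ is $\EE\prod_{i<j}\deg X_i$. By H\"older's inequality and stationarity it is at most $\EE[\deg(\rho)^j]$, which gives the second claim.
\end{proof}

The next lemma is a first moment bound of the kind used in~\cite{BCL}.

\begin{lemma}\label{lem_pocket}
There is $\kappa_0>0$ such that, uniformly for $k=O(\log n)$, the root face lies in a bond $A$ with $|A|=k$ and $|\partial A|\le\kappa_0k$ with probability at most $Ce^{-ck}$.
\end{lemma}

\begin{proof}
Let $\ell=|\partial A|\le k$. Glue the triangles of $A$ along the edges that have both sides in $A$. This gives a rooted surface of some genus $j$, with $b\ge1$ boundary circles of total length $\ell$. Coning off each circle shows that there are at most $\binom{k+\ell}{\ell}\tau(\frac{k+\ell}2,j)$ such surfaces.

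In the original triangulation, replace the interior of this surface by $b$ such cones. The result is connected, has $2n-k+\ell$ faces, and has genus $g_n-j-b+1$. One oriented edge per cone records the gluing, and the first of these serves as a root. By \eqref{eq_ratio} and \eqref{eq_small}, for fixed $\eps>0$ and large $n$, the probability for given $k$ and $\ell$ is at most
\[\sum_{j,b}\binom{k+\ell}{\ell}C_\eps(C_\eps k^2)^j\Big(\frac{e^\eps}{\lambda_0}\Big)^{\frac{k+\ell}2}(6n)^{b-1}\Big(\frac C{n^2}\Big)^{j+b-1}(\lambda e^\eps)^{\frac{k-\ell}2}
\le C^{\ell+1}\binom{k+\ell}{\ell}\Big(\frac{e^{2\eps}\lambda}{\lambda_0}\Big)^{k/2}.\]
Choose $\eps$ with $e^{2\eps}\lambda<\lambda_0$, then $\kappa_0$ small, and sum over $\ell\le\kappa_0k$.
\end{proof}

\subsection{Explorations rarely fail}\label{sec_fail}

We first construct a large family of fillings of a boundary, each of which can be recognized after it has been glued.

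\begin{lemma}\label{lem_filling}
For each $p\ge1$ there is an integer $0\le j_p\le Cp$ such that, for $k\in\{1,2\}$, $g\ge1$ and all $m,p_1,\dots,p_k$,
\[|\T_{p_1,\dots,p_k}(m,g)|\le\Big|\T_{1,\dots,1}\Big(m+\sum_ij_{p_i},\,g\Big)\Big|\ \prod_{i=1}^k\big(Cp_i\,c_{p_i}\lambda^{j_{p_i}/2}\big).\]
\end{lemma}

\begin{proof}
Fix an algorithm, and explore $\widehat\TT$ until the perimeter first equals $p$. The perimeter increases by at most $1$ per step. By (T3), if $C$ is large, then for every $p$ the final size is at most $Cp$ with probability at least $1/2$. So some size $j_p\le Cp$ has probability at least $c/p$. Let $\cF_p$ be the set of possible final regions of this size. By (T2),
\[|\cF_p|\,c_p\lambda^{j_p/2}\ge c/p.\]

Take a map in $\T_{p_1,\dots,p_k}(m,g)$ and regions $\e_i\in\cF_{p_i}$. Glue the $i$-th boundary to the hole of $\e_i$, matching its root with the edge that the algorithm would peel next. We obtain a map with $k$ boundaries of length $1$.

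Now run the algorithm in this map from the $i$-th boundary. It repeats the steps that produced $\e_i$: whenever the hole splits, one side is the disc that was added in $\e_i$, and the other side has positive genus. Stopping when the perimeter first equals $p_i$ thus recovers $\e_i$. Hence the gluing is injective, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop_fail}
Fix $C_1>0$. Uniformly over algorithms, the probability that the exploration of $\widehat{\mathbf T}_{2n,g_n}$ fails from a region of size at most $C_1\log n$ is at most $n^{-1+o(1)}$.
\end{proposition}

\begin{proof}
Fix a possible history of $k$ steps, leading to a region $\e$ of size at most $C_1\log n$ and perimeter $p$. Note that $k\le|\e|$ and $p\le k+1$. With $m=2n-|\e|$, the number of triangulations whose exploration has this history and fails at the next step is at most
\[\sum_{p_1+p_2=p+1}\Big(|\T_{p_1,p_2}(m,g_n-1)|+\sum_{m_1+m_2=m}\ \sum_{\substack{h_1+h_2=g_n\\h_1,h_2\ge1}}|\T_{p_1}(m_1,h_1)|\,|\T_{p_2}(m_2,h_2)|\Big).\]
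Fix $p_1,p_2$ and set $n'=(m+j_{p_1}+j_{p_2})/2=n+O(\log n)$. This is an integer, because the size and the perimeter of an explored region have opposite parities. By Lemma~\ref{lem_filling}, \eqref{eq_root} and \eqref{eq_cut}, the corresponding term is at most
\[Cp^2c_{p_1}c_{p_2}\lambda^{(j_{p_1}+j_{p_2})/2}\Big(n\,\tau(n'+1,g_n-1)+n^{-2+o(1)}\tau(n'-1,g_n)\Big).\]
By \eqref{eq_ratio}, the last factor is at most $n^{-1+o(1)}\lambda^{n-n'}\tau(n,g_n)$. We have $n-n'=(|\e|-j_{p_1}-j_{p_2})/2$, and $c_{p_1}c_{p_2}\le Cc_p$ by (T2). So the probability of following this history and then failing is at most $n^{-1+o(1)}\w(\e)$.

Finally, $\w(\e)$ is the probability that the same algorithm has this history on $\widehat\TT$. For each $k$ these weights sum to at most $1$, and there are $O(\log n)$ values of $k$.
\end{proof}

\section{Preliminaries: geometry}

\subsection{Isoperimetry}

In the language of bonds, the isoperimetric inequality of Budzinski, Chapuy and Louf reads as follows.

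\begin{theorem}[\cite{BCL}]\label{thm_iso}
There are $K_0,\delta>0$ such that the following event $\cI$ holds whp: every bond $A$ of $\bT$ with $K_0\log n\le|A|\le n$ satisfies $|\partial A|\ge\delta|A|$.
\end{theorem}

We need a version for sets of vertices. For $0<\kappa\le1$, let $I_\kappa$ be the union of the bonds $A$ with $|A|\le n$ and $|\partial A|<\kappa|A|$.

\begin{lemma}\label{lem_iso}
Let $U$ be a set of vertices with $\vol U\le3n$.
\begin{itemize}
\item[(a)] We have $|\partial U|\ge\frac\kappa6(\vol U-3|I_\kappa|)$.
\item[(b)] On $\cI$, we have $|\partial U|\ge c\vol U/\log n$.
\item[(c)] On $\cI$, if $U$ is connected and $\vol U\ge3K_0\log n$, then $|\partial U|\ge c\min(\vol U,n/\log n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S$ be a connected set of at most $n$ faces. Every component of its complement is a bond. There are two cases.
\begin{itemize}
\item[(i)] One of these components has at least $n$ faces. Then $S$ is contained in a bond $\bar S$ with $|\bar S|\le n$ and $\partial\bar S\subset\partial S$. In particular $S\subset I_\kappa$ or $|\partial S|\ge\kappa|S|$.
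\item[(ii)] They all have fewer than $n$ faces. Summing over them gives $|\partial S|\ge\kappa(n-|I_\kappa|)$.
\end{itemize}
Given any set $A$ of faces, apply this to the components of the smaller of $A$ and its complement. We get
\begin{equation}\label{eq_faces}
|\partial A|\ge\kappa\big(\min(|A|,2n-|A|)-|I_\kappa|\big).
\end{equation}

Now let $A$ be the set of faces incident to $U$. Exactly $|\partial U|$ faces have corners both in and outside $U$, and each has at most one side in $\partial A$. Hence
\[|\partial A|\le|\partial U|,\qquad\tfrac13\vol U\le|A|\le\tfrac13\vol U+|\partial U|.\]
Then \eqref{eq_faces} gives $|\partial U|\ge\kappa(\frac13\vol U-|\partial U|-|I_\kappa|)$, which implies (a).

On $\cI$, the set $I_\kappa$ is empty for $\kappa=1/(K_0\log n)$ and $n$ large. This proves (b), and also (c) when $\vol U\ge n$. In the remaining case of (c), the set $A$ is connected and $K_0\log n\le|A|\le n$. So $|\partial A|\ge\delta|A|$ in case (i), and $|\partial A|\ge n/(K_0\log n)$ in case (ii).
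\end{proof}

For a set $O$ of vertices, the successive positions of the walk in $O$ form the \emph{trace chain}. Its matrix $Q$ is reversible with respect to $\pi$ restricted to $O$. By the Dirichlet principle,
\begin{equation}\label{eq_trace}
\sum_{x\in O}\pi(x)f(x)(f-Qf)(x)=\min\{\cE(\tilde f):\tilde f=f\text{ on }O\}.
\end{equation}
The next lemma is a form of the existence of large expander subgraphs~\cite{LL}. We include a proof, which uses an idea of Vir\'ag~\cite{Vir}.

\begin{lemma}\label{lem_expander}
For every $\eta\in(0,1/10)$ there is $\gamma>0$ such that the following holds for $n$ large. With probability at least $1-\eta$, there is a set $O$ with $\pi(O)\ge1-\eta$ for which all non-trivial eigenvalues of $Q$ have modulus at most $1-\gamma$.
\end{lemma}

\begin{proof}
Let $\kappa\le\min(\delta,\kappa_0)$. On $\cI$, the bonds that make up $I_\kappa$ have between $1/\kappa$ and $K_0\log n$ faces. So $\EE[|I_\kappa|\one_\cI]\le Cne^{-c/\kappa}$ by Lemma~\ref{lem_pocket}. Fix $\kappa$ such that $|I_\kappa|\le\eta n$ with probability at least $1-\eta$. On this event, Lemma~\ref{lem_iso}(a), applied to $U$ or to its complement, gives $|\partial U|\ge\frac\kappa{24}\vol U$ whenever $6\eta n\le\vol U\le4n$.

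Let $W$ maximize $\frac\kappa{25}\vol W-|\partial W|$ among sets of volume at most $4n$. The maximum is non-negative, so $\vol W<6\eta n$. Let $O$ be the complement of $W$. If $U\subset O$ and $\vol U\le3n$, then the number of edges between $U$ and $O\setminus U$ is at least
\[|\partial(W\cup U)|-|\partial W|\ge\tfrac\kappa{25}\vol U.\]
Since $Q\ge P$ on $O\times O$, Cheeger's inequality~\cite{LP} bounds the spectral gap of $Q$ below by $\frac12(\kappa/25)^2$. Extending $f$ by zero in \eqref{eq_trace} shows that the eigenvalues of $Q$ are at least $-\frac12$.
\end{proof}

We record two consequences. First, for $x,y\in O$,
\begin{equation}\label{eq_Q}
Q^k(x,y)\le\sqrt{\deg y/\deg x}\;(1-\gamma)^k+\frac{\deg y}{3n}.
\end{equation}
Second, let $\cM$ be the event that $O$ exists and that, for every $s\ge0$, at least half of $X_0,\dots,X_s$ lie in $O$. The maximal ergodic inequality gives
\begin{equation}\label{eq_M}
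\PP(\cM)\ge1-3\eta.
\end{equation}
On $\cM$ we have $X_0\in O$, and a visit to $O$ at time $s$ is the $k$-th step of the trace chain for some $k\in[\frac{s-1}2,s]$.

\subsection{Two walks bound a small region}

\begin{proposition}\label{prop_fill}
For every $C_1$ there is $C_2$ such that the following holds. Let $X,X'$ be walks of length $t$ from $\rho$, independent given $\bT$. Consider the event that $\cI$ holds, that
\[X_t=X'_t\qquad\text{and}\qquad\sum_{s=0}^t(\deg X_s+\deg X'_s)\le C_1\log n,\]
and that no set of at most $C_2\log n$ faces fills $(X,X')$. Its probability is at most $n^{-1+o(1)}$.
\end{proposition}

\begin{proof}
We peel $\widehat{\mathbf T}_{2n,g_n}$ along $X$ and then along $X'$, as in~\cite{BC13}. To make a step from a vertex $x$, peel edges incident to $x$ until $x$ is no longer on the hole. Then choose an edge out of $x$ using an independent uniform variable, ignoring the two edges that were added at the root. Conditionally on the uniform variables, this is a deterministic algorithm. Each peeling step reveals a new corner at $x$, so at most $\deg x+4$ of them are needed. On our event, there are at most $5C_1\log n$ peeling steps in total.

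At any stage, the explored faces of $\bT$, if there are any, form a bond with at most $5C_1\log n+1$ boundary edges. On $\cI$, one of its two sides has at most $C_2\log n$ faces, for a suitable $C_2$. It must be the explored side, since the other one has genus $g_n$. By Proposition~\ref{prop_fail}, the probability that our event occurs and that the exploration fails is at most $n^{-1+o(1)}$.

If the exploration does not fail, both walks lie in the explored disc. When $X_t=X'_t$ they form a closed path there, which is the boundary modulo $2$ of a set of faces of the disc. Removing the faces added at the root leaves a set of at most $C_2\log n$ faces that fills $(X,X')$.
\end{proof}

\subsection{Thin bigons}\label{sec_bigon}

This subsection is deterministic. Fix an integer $L\ge1$ and a path with vertices $x_0,\dots,x_t$ in a triangulation. A time $s\in[0,t]$ is \emph{$r$-regular} if
\[d(x_s,x_u)>r\qquad\text{for all }u\in[0,t]\text{ with }|u-s|\ge Lr.\]
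Let $D\ge1$ be an integer and $R\ge LD$ an even integer. A time $s$ is \emph{straight} if it is $2R$-regular and at most $R/4$ times in $[s-2LR,s]$ fail to be $D$-regular.

The next lemma is an averaged version of the argument by which a subquadratic isoperimetric inequality implies hyperbolicity~\cite{Gro,Bow}.

\begin{lemma}\label{lem_bigon}
Let $\omega$ and $\omega'=(x_0,\dots,x_t)$ be two paths with the same endpoints, and let $A$ fill $(\omega,\omega')$. Then at most $8L|A|/D$ straight times $s$ of $\omega'$ satisfy $d(x_s,\omega)>R$.
\end{lemma}

\begin{proof}
Fix such a time $s$. It cuts $\omega'$ into a \emph{past} and a \emph{future}. The \emph{level} of a vertex is its distance to $x_s$, and an \emph{$r$-edge} is an edge between levels $r$ and $r+1$. Among the integers $r\in[R/2,R)$, discard the levels of the vertices $x_u$ for which $u\le s$ is not $D$-regular. Since $s$ is straight, at least $R/4$ values remain. Fix one of them.

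The path $\omega$ uses no $r$-edge. An $r$-edge of the past has its lower endpoint at some $x_u$, where $u\le s-r$ is $D$-regular. An $r$-edge of the future has its lower endpoint at some $x_{u'}$ with $u'\ge s+r$. As $u'-u\ge R\ge LD$, we have
\begin{equation}\label{eq_far}
d(x_u,x_{u'})>D.
\end{equation}
In particular, no $r$-edge belongs to both the past and the future.

In every triangle, either zero or two sides are $r$-edges. So the duals of the $r$-edges form disjoint cycles. The future goes from level $0$ to the vertex $x_t\in\omega$, whose level exceeds $R$. It therefore crosses one of these cycles, say $\Gamma$, an odd number of times. Each edge of $\partial A$ that crosses $\Gamma$ belongs to the past or to the future, and an odd number of them belong to the future.

These edges are matched in pairs by the maximal runs of faces of $A$ along $\Gamma$. By parity, some run joins an edge of the past to an edge of the future. Consecutive $r$-edges along $\Gamma$ have equal or adjacent lower endpoints, so by \eqref{eq_far} this run contains at least $D$ faces.

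Different values of $r$ give different faces. We have thus assigned to $s$ at least $RD/4$ faces of $A$, all of whose vertices lie in $B_R(x_s)$. If a face is assigned to both $s$ and $s'$, then $d(x_s,x_{s'})\le2R$, and so $|s-s'|<2LR$. Each face is therefore assigned to at most $2LR$ times, and the lemma follows.
\end{proof}

\section{Proof of Theorems~\ref{thm_cutoff} and~\ref{thm_kernel}}

\subsection{Entropy, speed and regular times}

The following lemma is due to Curien~\cite{Cur} for triangulations without loops. In our setting it follows quickly from the above.

\begin{lemma}\label{lem_entropy}
There are constants $\h,\s\in(0,\infty)$ such that, on $\TT$, almost surely and in $L^1$,
\[-\tfrac1k\log P^k(X_0,X_k)\to\h\qquad\text{and}\qquad\tfrac1k\,d(X_0,X_k)\to\s.\]
Moreover, on $\bT$,
\begin{equation}\label{eq_blocks}
\lim_{K\to\infty}\ \limsup_{n\to\infty}\ \EE\Big|-\tfrac1K\log P^K(X_0,X_K)-\h\Big|=0.
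\end{equation}
\end{lemma}

\begin{proof}
Both sequences are subadditive, and $0\le-\log P^K(X_0,X_K)\le\sum_{i<K}\log\deg X_i$. For fixed $K$, the right-hand side is uniformly integrable by Lemma~\ref{lem_degree}. So Kingman's theorem and (T4) give the two limits, and (T1) gives \eqref{eq_blocks}.

To see that $\h>0$, apply Lemma~\ref{lem_expander} with $\eta=1/20$. Outside an event of probability $4\eta+C/K$, the event $\cM$ holds, $X_K\in O$ and $\deg X_K\le K$. At most $e^{\gamma K/4}$ vertices $y$ satisfy $P^K(\rho,y)\ge e^{-\gamma K/4}$. Hence \eqref{eq_Q} gives
\[\limsup_{n\to\infty}\PP\big(P^K(\rho,X_K)\ge e^{-\gamma K/4}\big)\le\tfrac15+\tfrac CK+e^{\gamma K/4}K^{3/2}(1-\gamma)^{(K-1)/2}.\]
Letting $K\to\infty$ shows that $\h\ge\gamma/4$.

Finally, on $\TT$, the probability that $X_k\in B_r(\rho)$ and $P^k(\rho,X_k)\le e^{-\h k/2}$ is at most $|B_r(\rho)|e^{-\h k/2}$. By (T3) this tends to $0$ for $r=ck$ with $c$ small, so $\s>0$.
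\end{proof}

From now on $L=\lceil2/\s\rceil$ and $t\sim a\log n$. Regular times refer to the path $(X_0,\dots,X_t)$. Regularity is not a local property, because $t\to\infty$.

\begin{lemma}\label{lem_regular}
Let $\eps_r=\limsup_n\max_{s\le t}\PP(s\text{ is not $r$-regular})$. Then $\eps_r\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
By stationarity and reversibility, it is enough to bound the probability that $X_u\in B_r(\rho)$ for some $u\in[Lr,t]$. Fix $M\ge Lr$. By (T1), the times $u\le M$ contribute in the limit at most the probability that the walk on $\TT$ visits $B_r(\rho)$ at some time $u\ge Lr$. This bound does not depend on $M$, and it tends to $0$ as $r\to\infty$ since $L\s\ge2$.

It remains to show that, for fixed $r$, the contribution of $u\in[M,t]$ vanishes as $n\to\infty$ and then $M\to\infty$. The variable $\vol B_r(\rho)$ is tight by (T1). When it is at most $V$, the walk goes from any point of the ball to $\rho$ within $r$ steps with probability at least $V^{-r}$. So it suffices to consider returns to $\rho$. By \eqref{eq_Q} and \eqref{eq_M}, for every $\eta$,
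\[\PP\big(\exists u\in[M,t+r]:X_u=\rho\big)\le3\eta+\sum_{k\ge(M-1)/2}(1-\gamma)^k+\frac{(t+r)\,\EE\deg\rho}{3n}.\]
Let $n\to\infty$, then $M\to\infty$, and finally $\eta\to0$.
\end{proof}

\subsection{The heat kernel: proof of Theorem~\ref{thm_kernel}}

\paragraph{Lower bound on $P^t(\rho,X_t)$.} Cut the walk into blocks of length $K$. Subadditivity and stationarity give
\[\EE\big(-\log P^t(\rho,X_t)-\h t\big)^+\le\frac tK\,\EE\big|-\log P^K(X_0,X_K)-\h K\big|+K\,\EE\log\deg\rho.\]
By \eqref{eq_blocks}, the left-hand side is $o(t)$. Also, there are at most $n$ vertices, so $\PP(P^t(\rho,X_t)\le n^{-1-\xi})\le n^{-\xi}$. Thus, for every $\xi>0$, whp $P^t(\rho,X_t)\ge n^{-\min(a\h,1)-\xi}$. The rest of this subsection proves the matching upper bound.

\paragraph{Good paths.} Fix $\alpha\in(0,1/7)$. A path $(x_0,\dots,x_t)$ is \emph{good} if:
\begin{itemize}
\item[(G1)] $\sum_s\deg x_s\le\Lambda t$;
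\item[(G2)] all but at most $\alpha t$ times are straight, with parameters $D$ and $R$;
\item[(G3)] at most $Vt$ vertices lie within distance $R$ of the path;
\item[(G4)] all but at most $\alpha t$ times $s\le t-K$ are $2K$-regular and satisfy $P^K(x_s,x_{s+K})\le e^{-(1-\alpha)\h K}$.
\end{itemize}
We choose the constants in the following order. By Markov's inequality, the walk then violates each condition with probability at most $\alpha$ for $n$ large.

First choose $\Lambda$, using Lemma~\ref{lem_degree}. Proposition~\ref{prop_fill} applies to pairs of walks satisfying (G1), and we fix $A_0$ such that its bound $C_2\log n$ is at most $A_0t$.

A given time fails to be straight with probability at most $\eps_{2R}+12L\eps_D+o(1)$. Using Lemma~\ref{lem_regular}, choose $D\ge8LA_0/\alpha$ and then $R\ge LD$, both large enough for (G2). Next choose $V$, using Lemma~\ref{lem_degree} again.

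Last, using Lemma~\ref{lem_regular} and \eqref{eq_blocks}, choose $K$ large enough for (G4) and such that
\begin{equation}\label{eq_K}
e^{\alpha\h K}\ge\max(2,\,2LKV/\alpha).
\end{equation}

\begin{lemma}\label{lem_follow}
For $n$ large, the following holds for every triangulation and every good path $\omega$ starting at $\rho$. Under $\bP_\rho$, the probability that the walk $X'$ is good, has the same endpoint as $\omega$, and that some set of at most $A_0t$ faces fills $(\omega,X')$, is at most $e^{-(1-7\alpha)\h t}$.
\end{lemma}

\begin{proof}
Let $N$ be the set of vertices within distance $R$ of $\omega$, so that $|N|\le Vt$. Call a pair of vertices $(x,y)$ \emph{costly} if
\[y\in N,\qquad|N\cap B_K(x)|\le e^{\alpha\h K},\qquad P^K(x,y)\le e^{-(1-\alpha)\h K}.\]
For every vertex $x$,
\begin{equation}\label{eq_costly}
\sum_{y:\,(x,y)\text{ costly}}P^K(x,y)\le e^{-(1-2\alpha)\h K}.
\end{equation}

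Suppose that $X'$ is as in the statement. By Lemma~\ref{lem_bigon} and (G2), there are at most $2\alpha t$ times at which $X'$ is outside $N$. As $s$ ranges over the $2K$-regular times, each vertex belongs to at most $2LK$ of the balls $B_K(X'_s)$. The sum of $|N\cap B_K(X'_s)|$ over these times is thus at most $2LKVt$, and by \eqref{eq_K} at most $\alpha t$ of its terms exceed $e^{\alpha\h K}$.

Together with (G4), this shows that $(X'_s,X'_{s+K})$ is costly for at least $(1-4\alpha)t-K$ values of $s$. A fraction at least $1/K$ of these values lie in a single class modulo $K$. Take a union bound over this class and over the set of costly times in it. By the Markov property and \eqref{eq_costly}, the probability is at most
\[K\,2^{t/K+1}\exp\Big(-(1-2\alpha)\h\big((1-4\alpha)t-K\big)\Big).\]
We conclude using $2^{t/K}\le e^{\alpha\h t}$ and $(1-2\alpha)(1-4\alpha)>1-6\alpha$.
\end{proof}

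\paragraph{Upper bound on $P^t(\rho,X_t)$.} Let $q(y)=\bP_\rho(X\text{ is good and }X_t=y)$. Then $\sum_yq(y)^2$ is the probability that two independent walks are good and have the same endpoint. Set $b=\min((1-7\alpha)a\h,1)$. Proposition~\ref{prop_fill} and Lemma~\ref{lem_follow} give
\[\EE\Big[\one_\cI\sum_yq(y)^2\Big]\le n^{-1+o(1)}+e^{-(1-7\alpha)\h t}=n^{-b+o(1)}.\]
The set $Y=\{y:P^t(\rho,y)\ge n^{-b+\alpha}\}$ has at most $n^{b-\alpha}$ elements. By the Cauchy--Schwarz inequality,
\[\EE\Big[\one_\cI\sum_{y\in Y}q(y)\Big]\le n^{-\alpha/2+o(1)}.\]
Therefore $\limsup_n\PP(X_t\in Y)\le4\alpha$. Since $\alpha$ is arbitrarily small, Theorem~\ref{thm_kernel} is proved.\qed

\subsection{Cutoff: proof of Theorem~\ref{thm_cutoff}}

The spectral gap is too small to deduce mixing from Theorem~\ref{thm_kernel} by an $L^2$ bound. We use hitting times instead, following Basu, Hermon and Peres~\cite{BHP}. Let $H_G$ be the hitting time of a set $G$, and let
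\[\sigma(k)=\max_U\|P^k\one_U-\pi(U)\|.\]

\begin{lemma}\label{lem_hit}
For all $x,u,k$ we have $\Delta_x(u+k)\le4\sigma(k)+\max_{\pi(G)\ge1/2}\bP_x(H_G>u)$.
\end{lemma}

\begin{proof}
Starr's maximal inequality~\cite{Sta} for reversible chains states that $\|\sup_j|P^{2j}f|\|\le2\|f\|$. Applying it to $f$ and $Pf$ gives $\|\sup_j|P^jf|\|^2\le8\|f\|^2$. Fix $U$ and take $f=P^k\one_U-\pi(U)$. By Markov's inequality, the set
\[G=\{y:|P^j(y,U)-\pi(U)|\le4\sigma(k)\text{ for all }j\ge k\}\]
has $\pi(G)\ge1/2$. Now apply the Markov property at time $H_G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_cutoff}]
First let $t=\lfloor(1-\eps)\h^{-1}\log n\rfloor$ and $Y=\{y:P^t(\rho,y)\ge n^{-1+\eps/2}\}$. By Theorem~\ref{thm_kernel}, $P^t(\rho,Y)\to1$ in probability. On the other hand $|Y|\le n^{1-\eps/2}$, so $\pi(Y)\le Mn^{-\eps/2}+\pi(\deg>M)$ for every $M$. By Lemma~\ref{lem_degree}, $\pi(Y)\to0$ in probability. Thus $\Delta_\rho(t)\to1$.

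Now let $t=\lceil\h^{-1}\log n\rceil$ and $k=\lfloor\eps t/4\rfloor$. Since $\Delta_\rho$ is non-increasing, it suffices to show that $\EE\Delta_\rho(t+3k+1)\to0$. Fix $\eta$, and let $\gamma$ and $O$ be as in Lemma~\ref{lem_expander}. We bound the two terms of Lemma~\ref{lem_hit} on the event that $O$ exists.

Let $f=P^k\one_U$. Then $0\le f\le1$, and $\cE(f)\le1/k$ because $(1-z)z^{2k}\le1/k$ on $[-\frac12,1]$. Let $\bar f$ be the mean of $f$ on $O$. By \eqref{eq_trace},
\[\Var_\pi f\le\eta+\sum_{x\in O}\pi(x)(f(x)-\bar f)^2\le\eta+\frac{\cE(f)}\gamma.\]
Hence $\sigma(k)^2\le\eta+1/(\gamma k)$.

Next, let $\pi(G)\ge1/2$. Then $G$ carries at least a quarter of the mass of $O$. So the restriction of $Q$ to $O\setminus G$ has norm at most $1-\gamma/4$, and the stationary trace chain avoids $G$ at times $0,\dots,k$ with probability at most $(1-\gamma/4)^k$. Choose $\xi>0$ such that $n^\xi(1-\gamma/4)^k\to0$. On the vertices $y$ with $P^t(\rho,y)\le n^{-1+\xi}$, the law of $X_t$ is bounded by $6n^\xi\pi$.

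Let $\cM'$ be the event $\cM$ for the shifted walk $(X_{t+s})_{s\ge0}$. On $\cM'$, we have $X_t\in O$ and the trace chain started there makes $k$ steps by time $t+2k+1$. Therefore
\[\bP_\rho(H_G>t+2k+1)\le\bP_\rho\big(P^t(\rho,X_t)>n^{-1+\xi}\big)+\bP_\rho(\cM'\text{ fails})+6n^\xi(1-\gamma/4)^k.\]
The right-hand side does not depend on $G$. Its expectation is at most $3\eta+o(1)$, by Theorem~\ref{thm_kernel}, stationarity and \eqref{eq_M}. Altogether,
\[\limsup_{n\to\infty}\EE\Delta_\rho(t+3k+1)\le4\eta+4\sqrt\eta,\]
and $\eta$ is arbitrary.

Finally, there are $(1-2\theta+o(1))n$ vertices, so the uniform law on them is at most $C\pi$. Both limits therefore hold for a uniform starting vertex as well.
\end{proof}

\section{Proof of Theorem~\ref{thm_worst}}

\subsection{Upper bounds}

We work on $\cI$. Lemma~\ref{lem_iso}(b) and Cheeger's inequality give $\trel\le C\log^2n$. Since the spectrum lies in $[-\frac12,1]$, we get $\sigma(k)\le1/32$ for some $k\le C\log^2n$. By Lemma~\ref{lem_hit} and Markov's inequality, the bound $\tmix(1/4)\le C\log^2n$ follows from the next lemma. As in~\cite{FR07}, only connected sets matter; the argument with voltages is that of~\cite{LMS}.

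\begin{lemma}
On $\cI$, we have $\mathbf E_xH_G\le C\log^2n$ for all $x$ and all $G$ with $\pi(G)\ge1/2$.
\end{lemma}

\begin{proof}
Assume $x\notin G$. Let $\varphi$ be the voltage of a unit current from $x$ to $G$, with $\varphi=0$ on $G$, and let $U_z=\{\varphi\ge z\}$. Then
\[\mathbf E_xH_G=\sum_y\varphi(y)\deg y=\int_0^{\varphi(x)}\vol U_z\,dz.\]
For $0<z\le\varphi(x)$, the set $U_z$ contains $x$ and has volume at most $3n$. It is connected by the maximum principle. The voltage drops along $\partial U_z$ are positive and sum to $1$, so at least half of them are at most $2/|\partial U_z|$.

Let $J_j$ be the interval of values $z>0$ with $2^j\le\vol U_z<2^{j+1}$, and let $e_j\le2^j$ be a lower bound for $|\partial U_z|$ on $J_j$. If $z\in J_j$, lowering $z$ by $2/e_j$ adds at least $e_j/2$ to the volume. So $J_j$ has length at most $6\cdot2^j/e_j^2$, and
\[\mathbf E_xH_G\le12\sum_{j:\,2^j\le3n}4^j/e_j^2.\]
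We can take $e_j=1$ when $2^j<3K_0\log n$. Otherwise Lemma~\ref{lem_iso}(c) allows $e_j=c\min(2^j,n/\log n)$. The sum is then $O(\log^2n)$.
\end{proof}

\subsection{Lower bounds}

We look for a long thin tube, much as in the bound on the Cheeger constant in~\cite{BCL}. A \emph{tip} is a vertex of degree $1$; it is the centre of a cap. A \emph{ring} is the annulus made of two triangles, bounded by two loops whose vertices are joined by two edges. A \emph{tower} of height $k$ is a cap followed by $k$ rings, each glued to the previous one along a loop. Every tip lies in a maximal tower. In positive genus, distinct maximal towers have no face in common.

\begin{lemma}\label{lem_tower}
Whp, $\bT$ contains a tower of height $\lfloor c\log n\rfloor$.
\end{lemma}

\begin{proof}
By \eqref{eq_root}, the probability that $\rho$ is the tip of a tower of height $1$ is $\tau(n-2,g_n)/\tau(n,g_n)$, which tends to $\lambda^2$. By (T4), the law of $\TT$ is extremal among laws invariant under rerooting~\cite{AL}. So in (T1) the empirical frequencies of local patterns converge in probability. Consequently, whp, the number $N$ of tips and the total height $H$ of the maximal towers are both at least $\lambda^2n$.

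Condition on $N$, and reroot at a uniform tip. The result is uniform among triangulations of the same size and genus that have $N$ tips and are rooted at a tip. Now condition also on the triangulation obtained by deleting all the rings of the maximal towers. This determines $H$, and the heights are uniform among $N$-tuples of non-negative integers with sum $H$.

Equivalently, the heights are independent geometric variables with ratio $z=H/(H+N)\ge\lambda^2/2$, conditioned to have sum $H$. The conditioning event has probability
\[\frac N{H+N}\binom{H+N}Hz^H(1-z)^N\ge(2n+1)^{-2}.\]
So the probability that all heights are less than $k$ is at most $(2n+1)^2\exp(-Nz^k)$. This tends to $0$ for $k=\lfloor c\log n\rfloor$ with $c$ small.
\end{proof}

Let $v_0,\dots,v_{k+1}$ be the vertices of such a tower, starting from the tip. Set $f(v_i)=k+1-i$, and $f=0$ elsewhere. Then $6n\,\cE(f)=2k+1$. The support of $f$ has measure at most $1/2$, so $6n\Var_\pi f\ge3n\|f\|^2\ge k^3/6$. Hence $\trel\ge k^2/18\ge c\log^2n$ whp.

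Finally, $\tmix(\eps)\ge(\trel-1)\log\frac1{2\eps}$ for every reversible chain~\cite{LP}. With $\eps=1/4$, this gives the lower bound on $\tmix(1/4)$. For $\eps$ small, the right-hand side exceeds twice our upper bound on $\tmix(1/4)$. This completes the proof of Theorem~\ref{thm_worst}.\qed

\section{Discussion and conjectures}

\subsection{Typical starting points}

We do not know a closed formula for $\h(\theta)$. Our proof also gives no bound better than $o(\log n)$ on the width of the cutoff. By analogy with~\cite{BLPS}, we expect Gaussian fluctuations of the entropy to govern it.

\begin{conjecture}
There is $v(\theta)>0$ such that, for every real $z$, the distance $\Delta_\rho(\lfloor\h^{-1}\log n+zv\sqrt{\log n}\rfloor)$ converges in probability to $\PP(\mathcal N>z)$, where $\mathcal N$ is a standard Gaussian variable.
\end{conjecture}

Let $D_\theta\log n$ be the typical distance in $\bT$~\cite{Lions2}. The walk must travel that far before it mixes, so Theorem~\ref{thm_cutoff} implies $D_\theta\le\s/\h$. On the giant component, the corresponding inequality is strict because of a dimension drop for harmonic measure~\cite{BLPS}.

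\begin{conjecture}
For every $\theta\in(0,1/2)$, we have $D_\theta<\s/\h$.
\end{conjecture}

\subsection{The spectral gap}

Towers give the right order for $\trel$, but there is no reason for them to be the best traps. The optimal trap should solve a variational problem that balances its resistance, its volume and its probability.

\begin{conjecture}
The ratios $\trel/\log^2n$ and $\tmix(1/4)/\log^2n$ converge in probability to constants depending on $\theta$.
\end{conjecture}

\end{document}
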